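# Finite-time pinch-off in two-phase Stokes flow driven by surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth viscous drop in a second viscous fluid, moving under surface tension alone, can pinch in two in finite time. The result holds for the full three-dimensional Stokes equations, with no external force, for every sufficiently small positive viscosity ratio $\lambda$. The singularity is modelled on an exact self-similar solution with two conical ends. We construct this solution and determine its neck radius and cone slopes as $\lambda\to0$.

## 1. Introduction

Let $\Gamma(t)\subset\mathbb R^3$ be a closed surface with outer normal $n$ and curvature $\mathcal K=\operatorname{div}n$. The viscosity $\mu$ equals $\mu_{\rm in}>0$ inside and $\mu_{\rm out}>0$ outside. Put $\mathsf T=-pI+\mu(\nabla u+\nabla u^\top)$, and let $[\,\cdot\,]$ denote the outer value minus the inner value. The two-phase Stokes flow by capillarity is

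$$
\begin{gathered}
\operatorname{div}\mathsf T=0,\quad \operatorname{div}u=0\quad\text{off }\Gamma(t),\qquad (u,p)\to0\ \text{ at infinity},\\
[u]=0,\quad[\mathsf T]n=\sigma\mathcal Kn,\quad V_n=u\cdot n\quad\text{on }\Gamma(t).
\end{gathered}\tag{1.1}
$$

### Previous results

Matioc and Prokert [MP1, MP2] proved well-posedness, smoothing and a blow-up criterion for the planar problem. Prüss and Simonett [PS] treat drops in bounded containers in any dimension. These results leave open whether a singularity ever forms.

Experiments, computations and scaling arguments predict that in three dimensions the interface pinches self-similarly, forming two unequal cones. This picture is due to Lister and Stone [LS], Cohen, Brenner, Eggers and Nagel [CBEN], Zhang and Lister [ZL], and Sierou and Lister [SL]. To my knowledge, neither the existence of such a similarity solution nor any finite-time singularity of (1.1) has been proved.

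The closest rigorous results concern other problems.

- One-phase Navier–Stokes flows can form splashes [CCFGG, CS], also with surface tension (Giga and Gu [GG]). The curvature then stays bounded.
- For two inviscid fluids, splashes are impossible [FIL].
- Luo and Yang [LY] construct collapsing cavities for the one-phase Euler equations.
- Wheeler [W] proved pinch-off for surface diffusion, which is a local geometric equation.

### Results

All fields below are axisymmetric without swirl, and $(r,z)$ are cylindrical coordinates. Put $\lambda=\mu_{\rm in}/\mu_{\rm out}$.

**Theorem 1.** *There is $\lambda_0>0$ with the following property. For $0<\lambda<\lambda_0$ and $\sigma>0$, problem (1.1) has a smooth solution on a finite interval $[0,T)$, consisting of embedded surfaces of revolution diffeomorphic to a sphere, such that:*

1. *As $t\to T$, the surface converges to the boundary of two drops of positive volume that touch at a single conical point.*
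2. *The maximum of the norm of the second fundamental form is comparable to $(T-t)^{-1}$.*
3. *After translation along the axis and dilation by $2\mu_{\rm out}/(\sigma(T-t))$, the surface converges in $C^3_{\rm loc}$ to the surface $\Sigma$ of Theorem 2.*

From now on we normalize $\mu_{\rm out}=1$ and $\sigma=2$. A *conical profile* is a smooth surface $\Sigma=\{r=h(z),\ z\in\mathbb R\}$ with $h>0$, together with a solution $(u_\Sigma,p_\Sigma)$ of the Stokes equations and the two jump conditions, such that

$$(u_\Sigma+\mathbf x)\cdot n=0\ \text{ on }\Sigma,\qquad h'(z)\to\pm S_\pm\ \text{ as }z\to\pm\infty,\qquad S_\pm>0,$$

and, for all $k\ge1$ and in each phase,

$$|h^{(k)}|\le C_k\langle z\rangle^{1-k},\qquad|\nabla^ku_\Sigma|+|\nabla^{k-1}p_\Sigma|\le C_k\langle\mathbf x\rangle^{-k}.\tag{1.2}$$

Then $(T-t)\Sigma$ moves with the velocity $u_\Sigma(\mathbf x/(T-t))$. This velocity may grow logarithmically, as predicted in [LS].

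**Theorem 2.** *For every sufficiently small $\lambda>0$ there is a conical profile. As $\lambda\to0$,*

$$\min h\sim\lambda,\qquad S_+\sim\sqrt{2\lambda},\qquad S_-\sim3\sqrt2\,\lambda^{3/2}.$$

**Theorem 3.** *For any $\lambda>0$, every conical profile with $S_\pm<0.07$ is the blow-up limit of a closed solution with properties 1–3.*

Theorem 1 follows from Theorems 2 and 3. We do not claim that the profile is stable, or that it lies on the branch computed in [SL]. Computations for small $\lambda$ show oscillatory instabilities [FW]. The case $\lambda=1$ and the planar problem are not settled here.

### The mechanism

For small $\lambda$ there is a formal long-wave model, described in [SL, FW]. It has an explicit travelling front, in which a cone recedes and leaves behind a thread of arbitrary thickness. The outer fluid adds a weak logarithmic drift, which that model omits. The drift balances the tail of the front when the thread has radius about $\lambda(T-t)$.

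Section 2 reduces the full equations to an ODE system with small nonlocal errors. Working with holomorphic functions avoids a loss of derivatives at the stagnation point. Section 3 solves the system, and Section 4 closes up the ends.

### Standard tools

We use Schauder estimates for the Stokes Dirichlet and transmission problems [ADN], Caccioppoli's inequality for Stokes systems with bounded measurable viscosity [GM], and the following facts.

**(T1) Pipe flow** (see [G, Ch. VI] and [ADN]). In a straight circular pipe with axial variable $x$, let $F\in C^{0,1/2}$ and $G\in C^{1,1/2}$, where $G$ has mean zero on each cross-section. Then $-\Delta v+\nabla p=F$, $\operatorname{div}v=G$ has a unique solution $(v,\nabla p)\in C^{2,1/2}\times C^{0,1/2}$ with zero boundary values and zero flux. The estimate also holds with weights $e^{-c|x-x_0|}$ for small $c\geq0$.

**(T2) Wiener's lemma.** Consider a constant matrix plus convolution with an $L^1$ matrix kernel. If its symbol is invertible on $\mathbb R\cup\{\infty\}$, it has an inverse of the same form.

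**(T3) Conical points** [K, NS]. An elliptic transmission problem on a cone with smooth link has finitely many homogeneity exponents $s$ in each vertical strip. Suppose none has real part $b$ or $-1/2$. Then a finite-energy solution of the homogeneous problem near the vertex in $\mathbb R^3$ is a sum of power-logarithmic solutions with $-1/2<\operatorname{Re}s<b$ and a remainder $u_b$. The coefficients of the sum and $\||\mathbf x|^{-1/2-b}\nabla u_b\|_{L^2}$ are locally controlled by the $H^1$ norm.

**(T4) Maximal regularity** (see [Lu, Ch. 4]). On a closed surface and a compact time interval, a parabolic pseudodifferential equation of order one, with zero initial value and forcing in $L^\infty_tC^{k,1/2}$, has a unique solution in $L^\infty_tC^{k+1,1/2}$.

## 2. Reduction to an ODE system

### 2.1 Unknowns and spaces

Put

$$\varepsilon=\sqrt{8\lambda},\qquad L=\log(1/\varepsilon),\qquad\eta=\varepsilon^{3/4}.$$

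We describe the surface by

$$r=H(X),\qquad z=\xi(X)/\varepsilon,\qquad H'=H\theta,\qquad\xi'=H.$$

Its slope is $\varepsilon\theta$. The variable $x=X/\varepsilon$ measures length in units of the local radius. There are two further unknowns, $q$ and $w$. The inner pressure will be approximately $2q/H$. The mean inner axial velocity, relative to the interface, will be exactly $w/\varepsilon$.

Let $\mathbb S=\{|\operatorname{Im}X|<1/10\}$ and $\chi=e^{X/2}/(1+e^{X/2})$. Define a weight, depending only on $\operatorname{Re}X$, by

$$\varpi=\lambda+e^{-X/2}\quad(X\ge0),\qquad\varpi=\lambda+(1+|X|)^{-1}\quad(X\le0).$$

Write $|f|_k(X)=\|f(X+\varepsilon\,\cdot)\|_{C^{k,1/2}[-1,1]}$. The Banach space $\mathcal X^k$ consists of pairs $(f,f^c)$, where $f$ is holomorphic in $\mathbb S$ and real on $\mathbb R$, and $f^c\in\mathbb R$. Its norm is

$$\|f\|_k=|f^c|+\sup_{\mathbb S}\varpi^{-1}|f-f^c\chi|_k.$$

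We call $f^c$ the *cone value*. Operators that commute with translations act on each horizontal line. Their cone value is defined by applying them to the constant inputs $f^c$.

We use the following *locality principle*. Suppose such an operator $\Phi$ is holomorphic, $\Phi(0)=0$, and along horizontal lines

$$|\Phi(f)-\Phi(g)|_l(X)\le A\sup_{\tilde X}e^{-|X-\tilde X|}|f-g|_k(\tilde X).$$

Then $\|\Phi(f)\|_l\le CA\|f\|_k$. To see this, take $g=0$ if $\operatorname{Re}X\le0$, and $g=f^c$ otherwise.

Let $\mathcal A_M$ be the set of $Z=(\theta,q,w)$ such that

- $\|\theta\|_2+\|q-1\|_2+\|w\|_2+\|q'\|_1+\|w'\|_1\le M$, where $q'$ and $w'$ have cone value zero, and $|\theta|\le1$ on $\mathbb S$;
- $|\theta^c-\frac12|+|q^c-\frac23|+|w^c-\frac23|\le1/L$;
- $\int_0^X\theta\ge-M$ for $X\le0$, and $\int_0^X\theta\le M$ for $-1/\lambda\le X\le0$.

This set is convex. It is compact for locally uniform convergence together with convergence of cone values. Continuity will always refer to this topology.

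In this section constants may depend on $M$. All our operators are scale invariant, so in estimating them we may take $H(0)=1$. The definition of $\mathcal A_M$ gives, on the real axis,

$$
\begin{gathered}
\varpi\asymp\lambda+\langle\xi\rangle^{-1},\qquad H\le C\langle\xi\rangle,\qquad C^{-1}\le H\le C\varpi\langle\xi\rangle\ \ (X\le0),\\
\log\frac{H(\tilde X)}{H(X)}=\big(\tfrac12+O(1/L)\big)(\tilde X-X)+O(1)\qquad(X,\tilde X\ge0).
\end{gathered}\tag{2.1}
$$

Since $|\arg H|\le1/10$, the quantities $|H|$ and $|\xi(\tilde X)-\xi(X)|$ on a horizontal line are comparable to those on the real axis.

### 2.2 The outer fluid

Given $g=(g_1,g_2,g_3)$, place the force $(g_1e_r+g_2e_z)\,d\varphi\,dz$ on the surface and the source $2\pi Hg_3\,dz$ on the axis. Let $(u,p)$ be the resulting whole-space Stokes potential, with $u_z$ defined up to a constant. Taking traces from outside, set

$$\mathsf Ag=H\,\mathsf Tn,\qquad\mathsf Ug=(u_r,\partial_xu_z).$$

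Split the kernels into a near part and a far part with a smooth cutoff in $X-\tilde X$, equal to one on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Let $\mathsf A_0,\mathsf U_0$ be the near parts for the cylinder $\theta=0$.

**Lemma 4.** *Let $Z\in\mathcal A_M$ and let $\varepsilon$ be small.*

(a) *The maps $\mathsf A:\mathcal X^1\to\mathcal X^1$ and $\mathsf U:\mathcal X^1\to\mathcal X^2\times\mathcal X^1$ are uniformly bounded. They differ from $\mathsf A_0,\mathsf U_0$ by $O(\varepsilon L^2)$.*

(b) *There is a fixed convolution operator $\mathsf B$ in $x$, uniformly bounded on $\mathcal X^1$, with $\|\mathsf{AB}-I\|\le1/2$.*

(c) *For $g^0=(0,0,q-1)$ we have $\mathsf Ag^0=2(1-q)e_r+O(\varepsilon L^2)$ and $\mathsf Ug^0=(q-1,0)+O(\varepsilon L^2)$ in these spaces.*

*Proof.* (a) First consider the part $|x-\tilde x|\le20$. It depends analytically on $\varepsilon\theta$ in a fixed ball of $C^{2,1/2}$. Indeed, complete this piece of the surface to a closed surface and pull back to a fixed one. The single-layer potential then solves a transmission problem whose coefficients depend analytically on $\varepsilon\theta$, and which is invertible at $\theta=0$. The source term has a smooth kernel. So this part extends to complex $\theta$ and differs from the cylinder by $O(\varepsilon)$.

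For $|x-\tilde x|\ge10$ we have $|H|+|\tilde H|\le|z-\tilde z|/2$, where a tilde means evaluation at $\tilde X$. After angular integration the kernels are holomorphic functions of $\tilde H/H$, $(z-\tilde z)/H$ and $\varepsilon\theta$. In the required Hölder norms in $x$, they are bounded by

$$C|H|\,|z-\tilde z|^{-2}\,|d\tilde z|.\tag{2.2}$$

For the stress and $\partial_xu_z$, this is the decay of the differentiated fundamental solutions. For $u_r$ it follows because $u_r$ vanishes on the axis.

On $10\le|x-\tilde x|\le1/(2\varepsilon)$ the kernels therefore differ from those of the cylinder by $O(\varepsilon/|x-\tilde x|)$. So the near parts differ from $\mathsf A_0,\mathsf U_0$ by $O(\varepsilon L)$. This holds for all complex $\theta$ with $|\theta|<2$ and bounded $|\theta|_2$. Cauchy's estimate gives the same Lipschitz bound, and the locality principle applies.

By (2.2), the far kernels are bounded by $C\varepsilon k\,d\tilde X$, where

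$$k=\frac{H\tilde H}{(H+|\xi-\tilde\xi|)^2}$$

is evaluated at the real parts. We have $\int k\,d\tilde X\le2$. Using (2.1) and separating the range $|\tilde\xi|<|\xi|/2$, we obtain

$$\int k\tilde\varpi\,d\tilde X\le CL\varpi,\qquad\int_0^\infty k\,d\tilde X\le\frac{CH}{\langle\xi\rangle}\le C\varpi\quad(X\le0).$$

For $X\ge0$, it remains to compare the action on $\chi$ with the action on the constant $1$ for the exact cone $\theta=\theta^c$. The range $\tilde X\le0$ and the replacement of $\chi$ by $1$ on $\tilde X\geq0$ contribute $O(\varepsilon L\varpi)$. The range $\tilde X\geq0$, $|X-\tilde X|\ge10L$ contributes $O(\varepsilon\lambda)$.

On the remaining range, both kernels are $O(\varepsilon e^{-|X-\tilde X|/2})$. Their arguments have relative difference $O(L\varpi(\min(X,\tilde X)))$, by integration of $\theta-\theta^c$. The contribution is $O(\varepsilon L^2\varpi)$. This proves (a).

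(b) On the cylinder, the untruncated $\mathsf A$ is $-\frac12(g_1,g_2)$ plus convolution with an integrable kernel. We check that its $2\times3$ symbol has rank two everywhere.

At a nonzero frequency, take a single-layer potential with zero exterior traction. It vanishes outside by the energy identity, and then inside by uniqueness for the Dirichlet problem. So its density is zero. At frequency zero, $(0,1,0)\mapsto-e_z$ and $(0,0,1)\mapsto-2e_r$.

By (T2), $\mathsf A^*(\mathsf{AA}^*)^{-1}$ is a right inverse given by a finite measure. Truncate this measure to a large fixed interval and use (a).

(c) On the cylinder, a constant $g_3$ gives $u=g_3e_r/r$, so the formulas are exact for constants. The source kernels are smooth and $O(\langle x\rangle^{-2})$. Truncating them changes their integrals by $O(\varepsilon)$. The remaining error is the convolution of $\partial_xq=\varepsilon q'$ with a kernel of bounded variation and $L^1$ norm $O(L)$. Now use (a). ∎

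### 2.3 The inner fluid

**Lemma 5.** *Given $w$ and boundary data $(u_r,\partial_xu_z)$, there are fields $u,\tilde p$ in the tube and functions $d_1(X),d_2(X)$, linear in these data, with the following properties. The field $u$ has the given boundary values, its mean axial velocity relative to the boundary is $w/\varepsilon$, and*

$$-\Delta u+\nabla(\tilde p/H)=H^{-2}(8w/\varepsilon+d_2)e_z,\qquad\operatorname{div}u=d_1/H.$$

*On the boundary,*

$$\big(-\tilde pI+H(\nabla u+\nabla u^\top)\big)n=-\frac{4w}\varepsilon e_z+J,$$

*and $\|d_2\|_1+\|J\|_1\le C(\|w\|_2+\|w'\|_1+\|u_r\|_2+\|\partial_xu_z\|_1)$.*

*Proof.* Write points of the tube as $(H\mathbf s,z)$ with $|\mathbf s|<1$. Then $H\partial_z=\partial_x-\varepsilon\theta\,\mathbf s\cdot\nabla_{\mathbf s}$. Seek

$$u=u_z(x)e_z+u_r(x)\mathbf s+\frac{2w}\varepsilon(1-|\mathbf s|^2)e_z+v,$$

where $v$ has zero boundary values and zero flux. The transverse derivatives of the third term produce $8w/\varepsilon$ and $-4w/\varepsilon$. Every other term is bounded by the norms on the right, because $\partial_xw=\varepsilon w'$ and only derivatives of $u_z$ occur.

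For $\theta=0$, the remaining operator is

$$(v,\tilde p,d_1,d_2)\mapsto(-\Delta v+\nabla\tilde p-d_2e_z,\ \operatorname{div}v-d_1).$$

It has a bounded right inverse. Choose $d_1$ to remove the cross-sectional mean of the divergence, and apply (T1). If $\bar p$ is a mollification of the cross-sectional mean of the pressure, set $\tilde p=p-\bar p$ and $d_2=-\partial_x\bar p$.

The operator for general $\theta$ is an $O(\varepsilon)$ perturbation. A Neumann series gives a right inverse that is holomorphic in $\theta$ and bounded with exponential weights. The locality principle finishes the proof. ∎

### 2.4 The reduced system

**Proposition 6.** *For each $M$ and all small $\varepsilon$, there is a continuous map $Z\mapsto E=(E_1,E_2,E_3)$ on $\mathcal A_M$ such that*

$$\|E_1\|_2+\|E_2\|_1+\|E_3\|_1\le\eta,\qquad E_3^c=-\lambda\,(1+O(1/L)),$$

*with the following property. Suppose that $Z$, $H>0$ and $y$ solve*

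$$
\begin{gathered}
H'=H\theta,\qquad y'=H+E_3,\qquad y\theta=H+V,\qquad V:=q-1+E_1,\\
q'=q\theta-\tfrac12w+E_2,\qquad w'=-2V-2\theta w-E_3,
\end{gathered}\tag{R}
$$

*and that $\theta$ has limits $\theta(-\infty)<0<\theta(+\infty)$. Then the surface is a conical profile.*

*Proof.* Use $g=g^0+\mathsf B\psi$ outside. Inside, use Lemma 5 with boundary data $\mathsf Ug$ and pressure $(2q+\lambda\tilde p)/H$. The stress condition becomes

$$\mathsf Ag=2(H\mathcal K-q)n-\tfrac12\varepsilon we_z+\lambda J.\tag{2.3}$$

Here

$$H\mathcal K=(1+\varepsilon^2\theta^2)^{-1/2}-\varepsilon\,\partial_x\theta\,(1+\varepsilon^2\theta^2)^{-3/2},$$

so $\|H\mathcal K-1\|_1\le C\varepsilon$. By Lemmas 4 and 5, a Neumann series solves the linear equation (2.3), with $\|\psi\|_1\le C\varepsilon L^2$. Define

$$E_1=u_r-(q-1),\qquad E_2=-\varepsilon d_2/16,\qquad E_3=\partial_xu_z.$$

These are $O(\varepsilon L^2)$. The Neumann series converge uniformly, and by (2.1) the far integrals have uniformly small tails. So $E$ is continuous in $Z$.

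Suppose (R) holds. The equation for $q$ is the inner momentum equation. Integrating the divergence over a cross-section gives $d_1=w'+2\theta w+2V+E_3=0$. Choose the constant in $u_z$ so that $y=\varepsilon(z+u_z)$. Then $y\theta=H+V$ says that $(u+\mathbf x)\cdot n=0$. Cauchy's estimates bound all derivatives of $Z$ and $g$ on $\mathbb R$. Together with the potential representation and local Schauder estimates, this gives (1.2).

It remains to compute $E_3^c$. The cone values define a Stokes flow outside the cone $r=z\tan\phi_0$, where $\tan\phi_0=\varepsilon\theta^c$. By scaling, this flow satisfies $u(t\mathbf x)=u(\mathbf x)-A\log t\,e_z$ for some constant $A$. Thus $E_3^c=-A\tan\phi_0$.

Let $R=|\mathbf x|$ and $\Omega=\partial_ru_z-\partial_zu_r$. The vorticity equation forces $r\Omega$ to be affine in $z/R$, and $r\Omega$ vanishes on the negative axis. If $\Omega=0$, then $u_r$ has degree zero and solves $(\Delta-r^{-2})u_r=0$. It is therefore a multiple of $r/(R-z)$. Hence, up to a constant in $u_z$,

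$$(u_r,u_z)=A_1\Big(-\frac rR,\ -2\log(R-z)-\frac zR\Big)+A_2\Big(\frac r{R-z},\ \log(R-z)\Big),$$

and $A=2A_1-A_2$. On the cone, $u_r=A_2\cot(\phi_0/2)-A_1\sin\phi_0$, and $r$ times the tangential traction is

$$-2A_1(1+\cos\phi_0)+2A\sin^2\phi_0.$$

These two quantities equal $q^c-1+O(\eta)$ and, by (2.3), $-\varepsilon w^c/2+O(\varepsilon^2)$. Up to factors $1+O(1/L)$, this gives $A_1=\varepsilon/12$ and $A_2=-\varepsilon/12$. So $A=\varepsilon/4$ and $E_3^c=-\varepsilon^2/8=-\lambda$, to the same accuracy. ∎

## 3. Solving the reduced system

In this section constants are absolute. The symbol $\tilde O$ allows a fixed power of $L$.

**Proposition 7.** *There is $M$ such that the following holds for small $\varepsilon$. Suppose*

$$\|E_1\|_2+\|E_2\|_1+\|E_3\|_1\le\eta,\qquad\hat\lambda:=-E_3^c\in[\lambda/2,2\lambda].$$

*Then (R) has a solution with $Z\in\mathcal A_M$ and $H>0$ on $\mathbb R$, depending continuously on $E$. Uniformly as $\varepsilon\to0$,*

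$$\min H\sim\hat\lambda,\qquad\theta(+\infty)\to\tfrac12,\qquad\theta(-\infty)\sim-\tfrac32\hat\lambda.$$

*Proof of Theorem 2.* Propositions 6 and 7 compose to a continuous self-map of the nonempty compact convex set $\mathcal A_M$. By the Schauder–Tychonoff theorem it has a fixed point. This is a conical profile with $S_\pm=\varepsilon|\theta(\pm\infty)|$. ∎

We now prove Proposition 7.

### 3.1 The front and the differentiated equations

For $P=(q,w)$, put

$$\mathbf F(P,j)=\big(jq(q-1)-\tfrac12w,\ -2(q-1)(1+jw)\big).$$

If $H$ and $E$ are dropped, (R) becomes $P'=\mathbf F(P,1/y)$ with $y$ constant. For $y=-2/3$ it has the explicit solution $P_0=(q_0,w_0)$, where

$$q_0=1-\tfrac13\chi,\qquad w_0=\tfrac23\chi(2-\chi),\qquad\theta_0=\tfrac12\chi.$$

This is checked using $\chi'=\chi(1-\chi)/2$.

For a solution of (R), let $\omega=\theta'$ and $\beta=w'$. Since $V'=y\omega+E_3\theta$, we have

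$$y\omega=q\theta-\tfrac12w+E_2+E_1'-E_3\theta,\qquad\beta=-2V-2\theta w-E_3.\tag{3.1}$$

Differentiating gives

$$
\begin{aligned}
y\omega'&=(V+q-2E_3)\omega-\tfrac12\beta+E_3\theta^2+E_1''-\theta E_1'+E_2'-\theta E_3',\\
\beta'&=-2(y+w)\omega-2\theta\beta-2E_3\theta-E_3'.
\end{aligned}\tag{3.2}
$$

Substitute $y=(H+V)/\theta$ in (3.1). For $\theta$ near $1/2$ and $\omega$ small, this is an invertible linear system for $(q,w)$. So $(\theta,\omega,\beta)$ are coordinates wherever $y\ne0$, and (3.2) is (R) in these coordinates. A holomorphic solution of (3.2) therefore gives a solution of (R), also across isolated zeros of $y$.

Introduce complex parameters $|\nu|\le2\varepsilon^{1/2}$ and $|d|\le\varepsilon^{1/4}$. Set

$$m=3+\nu,\qquad S=\frac1{\sqrt{2(m-1)}},\qquad c=\frac1{mS}=\frac{2S}{1+2S^2},$$

$$\delta=\hat\lambda(1+d),\qquad\kappa=\tfrac34\hat\lambda.$$

We prescribe $H(0)=2\delta$, $y(0)=-c$ and $q(0)=q_0(0)$.

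### 3.2 The thread

On $X\le0$ use the variables $\alpha=H/y$, $j=1/y$ and $P=(q,w-2\alpha)$. Then $\theta=\alpha+jV$, and

$$\alpha'=\alpha j(V-E_3),\qquad j'=-\alpha j-E_3j^2.\tag{3.3}$$

Take $P$ in the ball $|P-P_0|\le\varepsilon^{2/5}\varpi$. Put $j_0=-\frac32e^{3\hat\lambda X/2}$, and note that $\int_{-\infty}^0e^{\hat\lambda X}\varpi\le CL$. Integrate the logarithmic derivatives in (3.3) backwards from $0$. A continuity argument gives

$$
\begin{gathered}
\alpha=-\tfrac32\hat\lambda(1+e^{X/2})\big(1+O(\varepsilon^{1/4})\big),\qquad j=j_0+O(\varepsilon^{1/4}),\\
|j|\le2e^{\hat\lambda X},\qquad|j+\tfrac32|\le C(\varepsilon^{1/2}+\lambda|X|).
\end{gathered}\tag{3.4}
$$

The same integration shows that changing $P$ by at most $D\varpi$ changes $\log\alpha$ by $\tilde O(D)$ and $j$ by $\tilde O(D\min(1,\eta+\lambda|X|))$. The other two equations read

$$P'=\mathbf F(P,j)+O(\eta\varpi).$$

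For $X\ll0$, the matrix $\partial_P\mathbf F(P_0,j_0)$ is close to

$$\begin{pmatrix}j_0&-1/2\\-2&0\end{pmatrix},$$

which varies slowly and has determinant $-1$. It therefore has a uniform exponential dichotomy on $X\le0$. As $\lambda\to0$, its unstable direction at $0$ tends to that of $P_0'(0)$, whose first component is nonzero. So $\partial_X-\partial_P\mathbf F(P_0,j_0)$, with the first component required to vanish at $0$, has a uniformly bounded inverse on $\varpi L^\infty$.

In the equation for $P-P_0$, the remaining terms are $O(\varepsilon^{1/2}\varpi)$ at $P=P_0$. Their Lipschitz constant on the ball is $\tilde O(\varepsilon^{1/4})$. Contraction gives a unique solution in the ball. It is holomorphic in $(\nu,d)$ and satisfies $P-P_0=O(\varepsilon^{1/2}\varpi)$.

### 3.3 The tail of the front

Continue this solution to $0\le X\le2L+10$. As $X\to+\infty$, the linearization about the front tends to a matrix with eigenvalues $-\frac12$ and $-1$. Variation of constants and a continuity argument give

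$$(\theta,q,w)=(\theta_0,q_0,w_0)+O(\varepsilon^{1/2}),\qquad y=-c+O(\eta),$$

$$H=\delta(1+e^{X/2})\big(1+\tilde O(\varepsilon^{1/2})\big).$$

Now regard (3.2) as a linear system. Its coefficients differ from those of the front by $O(\varepsilon^{1/2})$, and its forcing is $O(\lambda+\eta\varpi)$. Hence

$$(\omega,\beta)=(\theta_0',w_0')+\tilde O(\varepsilon^{1/2}e^{-X/2}).$$

These estimates persist in a fixed complex neighbourhood of the interval.

Define $X_1=2L+O(1)$ by $mH(X_1)=\varepsilon$. Since $\theta_0'=\frac14e^{-X/2}+O(e^{-X})$ and $w_0'=O(e^{-X})$, we find

$$\frac{\varepsilon\,\omega(X_1)}\kappa=1+d+\tilde O(\varepsilon^{1/2}),\qquad\beta(X_1)=\tilde O(\varepsilon^{3/2}),\qquad\theta(X_1)=S+O(\eta).\tag{3.5}$$

The last estimate holds because (3.1) and $y\theta=H+V$ give $c=2\theta/(1+2\theta^2)+O(\eta)$ at $X_1$.

By Rouché's theorem we may replace $d$ by the parameter

$$a=\varepsilon\,\omega(X_1)/\kappa-1,\qquad|a|\le\varepsilon^{1/3}.$$

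All data at $X_1$ are then holomorphic in $(\nu,a)$.

### 3.4 The cone and the stagnation point

Use $Y=mH$ as independent variable, in the sector

$$\mathcal S=\{|Y|\ge\varepsilon,\ |\arg Y|<1/40\}.$$

With $\mathsf D=Y\partial_Y$ we have $\partial_X=\theta\mathsf D$. Write

$$\omega=\kappa(Y^{-1}+\omega_1),\qquad\tfrac12m\beta+mS^2\hat\lambda=\kappa(1+b).\tag{3.6}$$

For $\vartheta\in\{0,\frac12\}$, define

$$[f]_\vartheta=\sup_{\mathcal S}\frac{|f|}{(1+|Y|^{-1})(1+|Y|)^\vartheta},\qquad N_\vartheta(\omega_1,b)=[b]_\vartheta+\sup_{\mathcal S}\frac{|Y\omega_1|+|Y\mathsf D\omega_1|}{(1+|Y|)^\vartheta}.$$

Let $\mathcal B$ be the set of triples $(\omega_1,b,\nu)$, with $\omega_1,b$ holomorphic and real on the real axis and $\nu$ real, such that

$$N_0(\omega_1,b)\le\varepsilon^{2/5},\qquad|\nu|\le\varepsilon^{1/2}.$$

Given such a triple, take the solution of §3.3 with $a=\varepsilon\omega_1(\varepsilon)$, and define

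$$\theta^2=\theta(X_1)^2+2\int_\varepsilon^Y\omega\,\frac{dY}Y,\qquad X=X_1+\int_\varepsilon^Y\frac{dY}{Y\theta}.$$

Then $\theta=S+O(\eta)$, $|\operatorname{Im}X|<1/15$ and $\varpi\asymp\lambda(1+|Y|^{-1})$. Define $(q,w)$ by (3.1). This gives

$$q=1-\frac1m+O(\eta),\qquad w=\frac1{mS}+O(\eta).$$

Substituting in (3.2), we obtain

$$
\begin{aligned}
(Y-1)\mathsf D\omega_1-\omega_1+b&=\nu/Y+f_1,\\
(\mathsf D+2)b+4Y\omega_1&=-\nu+f_2.
\end{aligned}\tag{3.7}
$$

Here we used $\frac{4m^2}{3(m-1)}-2m=-\nu+O(\nu^2)$. The remainder satisfies

$$[f]_0\le C(\eta+\nu^2+|\nu|N_0)\le C\eta.$$

The terms of order one have cancelled because $\kappa=3\hat\lambda/4$. This is the balance that selects the neck radius.

Put

$$\Lambda=Y^2(1-2Y)b+2Y^3(1-Y)\omega_1.$$

**Lemma 8.** *Given a number $\Lambda_0$ and holomorphic $f$ with $[f]_\vartheta<\infty$, system (3.7) has a unique holomorphic solution $(\omega_1,b,\nu)$ with $N_\vartheta<\infty$ and $\Lambda(\varepsilon)=\Lambda_0$. It satisfies*

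$$|\nu|\le C([f]_\vartheta+|\Lambda_0|),\qquad N_\vartheta\le CL\,([f]_\vartheta+|\Lambda_0|/\varepsilon).$$

*Proof.* Call the right-hand sides $F_1,F_2$. Direct differentiation gives

$$\partial_Y\Lambda=Y(1-2Y)F_2-2Y^2F_1.\tag{3.8}$$

This determines $\Lambda$, and hence $b(1)=-\Lambda(1)$.

The point $Y=1$ is a regular singular point with exponents $0$ and $1$. There, the first equation and its derivative give $\omega_1=b-F_1$ and $\mathsf Db=\mathsf DF_1$. So the only obstruction to a holomorphic solution with this value of $b(1)$ is the condition

$$6\Lambda(1)+F_2(1)+4F_1(1)-F_1'(1)=0.$$

For $F=(1/Y,-1)$ and $\Lambda_0=0$, equation (3.8) gives $\Lambda(1)=-\frac56+O(\varepsilon^2)$. The left side is then $-1+O(\varepsilon^2)$. So the condition determines $\nu$, with the stated bound.

The holomorphic solution is now unique up to a multiple of the homogeneous solution

$$\omega_h=(1-Y)(1-2Y)/Y,\qquad b_h=-2(1-Y)^2,$$

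on which $\Lambda$ vanishes. With $W=Y\omega_1$, the system reads

$$\mathsf DW=\frac Y{Y-1}(W-b+F_1),\qquad\mathsf Db=-4W-2b+F_2.$$

At infinity its exponents are $2$ and $-3$, and $(Y\omega_h,b_h)$ grows like $Y^2$. Exactly one choice of the multiple therefore gives growth at most $|Y|^\vartheta$. This choice satisfies the estimate on $|Y|\ge1/4$.

For $|Y|\le1/4$, put $K=[f]_\vartheta+|\Lambda_0|/\varepsilon$. By (3.8), $|\Lambda|\le CK|Y|$, so $|b|\le C(K/|Y|+|W|)$. Hence $|\mathsf DW|\le C(K+|YW|)$, and integration gives $|W|\le CLK$. ∎

Define a map on $\mathcal B$ as follows. Compute $f$ from the given triple. Compute $\Lambda_0$ from the values of $\omega$ and $\beta$ that the solution of §3.3 takes at $X_1$. Then apply Lemma 8. By (3.5), $\Lambda_0=\tilde O(\varepsilon^{3/2})$. The output has $\nu=O(\eta)$ and $N_0=\tilde O(\varepsilon^{1/2})$, so it lies in $\mathcal B$.

The set $\mathcal B$ is complete in the metric $\varepsilon^{-2/5}N_{1/2}+\varepsilon^{-1/2}|\nu|$. Let two inputs be at distance $D$. Cauchy's estimates in $(\nu,a)$ show that

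$$X_1,\qquad\theta(X_1)-S,\qquad\Lambda_0$$

change by $O(D)$, $O(\eta D)$ and $\tilde O(\varepsilon^{3/2}D)$, respectively. The change in $X(Y)$ grows only logarithmically in $Y$, and is $O(D(1+|Y|)^{1/2})$. The derivatives of $E$ that occur are $O(\eta\varpi)$. So $f$ changes by $O(\eta D)$ in $[\,\cdot\,]_{1/2}$.

By Lemma 8, the map is a contraction with constant $\tilde O(\varepsilon^{1/10})$. At its fixed point, $H,\theta,\omega$ and $\Lambda$ agree at $X_1$ with the solution of §3.3. Hence $\beta$ agrees too, and we have a solution of (R) on $\mathbb R$.

### 3.5 End of the proof of Proposition 7

Set $\theta^c=\theta(+\infty)$. For $X\ge0$, the estimates above give

$$|\theta-\theta^c|\le C\lambda/H,\qquad|y\omega|+|\beta|\le C\varpi.$$

Define $(q^c,w^c)$ by (3.1), with $\theta=\theta^c$, $E=E^c$ and zero left-hand sides. Put $\zeta=H-\theta^cy$. Then $q-q^c$, $w-w^c$ and $\zeta+V^c$ are $O(\varpi)$. Moreover,

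$$\theta-\theta^c=\frac{\zeta+V}y,\qquad\zeta'=\frac Hy(\zeta+V)-\theta^cE_3.$$

For $\operatorname{Re}X\ge X_1+1$, the solution and these bounds are already available on $|\operatorname{Im}X|\le1/30$. This region contains the zero of $y$, since $y=\frac23(Y-1)+o(1+|Y|)$.

Extend to the rest of $\mathbb S$ by integrating vertically. Use the variables $(q,w,\zeta)$ on the right and those of §3.2 on the left. Along these segments $1/y$ and $H/y$ are bounded, so Gronwall's inequality preserves the $O(\varpi)$ estimates.

The Hölder bounds follow from (R) away from the zero of $y$, and from Cauchy's estimates near it. The conditions on $\int_0^X\theta$ follow from $H=\alpha/j$ and (3.4). Thus $Z\in\mathcal A_M$ for an absolute constant $M$. Equations (3.3) and (3.4) also give the asymptotics of $\min H$ and of $\theta(-\infty)=\alpha(-\infty)$.

Finally, let $E_n\to E$. Any subsequential limit of the solutions satisfies the equations and bounds of both contraction arguments. By uniqueness it is the solution for $E$. The cone values converge because $|\theta-\theta^c|\le C\lambda/H$. ∎

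## 4. From the profile to a closed drop

We prove Theorem 3. The profile and $\lambda$ are now fixed. Analogous statements for local geometric flows are due to Stolarski [St], Lee and Zhao [LZ], and Wheeler [W]. Here we must also control the instantaneous influence of the distant parts of the drop on the neck.

### 4.1 Homogeneous solutions on the double cone

**Lemma 9.** *Let $\mu$ be the viscosity of the limiting double cone. The only power-logarithmic solutions of the homogeneous transmission problem with exponent $-\frac12\le\operatorname{Re}s\le0$ are the constants.*

*Proof.* We use a test function of the kind introduced in [KMS]. Let $R=|\mathbf x|$ and $t=z/R$. A solution of degree $s$ has a stream function $R^{s+2}f(t)$, where $f=(1-t^2)g$. Put

$$G=(1-t^2)g',\qquad N=(1-s)(s+2).$$

Up to the factor $R^{s-1}$, its strain components in spherical coordinates are

$$e_{RR}=-sf',\qquad e_{\phi\phi}-e_{\varphi\varphi}=(s+2)G,\qquad2e_{R\phi}=\sqrt{1-t^2}\,(f''+Ng).$$

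Test the equation with the stream function $R^{1-s}\bar f$ times a compactly supported function of $\log R$. Terms containing derivatives of that function integrate to zero. We obtain

$$Q_s(f,f):=\int_{-1}^1\mu\Big[3(N-2)|f'|^2+N|G|^2+(1-t^2)(f''+Ng)(\bar f''+N\bar g)\Big]dt=0.$$

Write $s=-\frac12+a+ib$ with $0\le a\le\frac12$. Then $\operatorname{Re}N=\frac94-a^2+b^2$ and $|\operatorname{Im}N|\le|b|$. Taking real parts,

$$0\ge\int\mu\Big[2|G|^2+3(\tfrac14-a^2)|f'|^2\Big]dt+b^2I,\tag{4.1}$$

where

$$I=\int\mu\Big[3|f'|^2+|G|^2-(1-t^2)|g|^2\Big]dt.$$

We claim that $I>0$ for $f\neq0$. Substitute $t=\sin\alpha$ and $\psi=(1-t^2)^{3/4}g$. Since $f'=G-2tg$, we get

$$I=\int_{-\pi/2}^{\pi/2}\mu\Big[4|\psi_\alpha|^2+(3\tan^2\alpha-1)|\psi|^2\Big]d\alpha.$$

Let $k$ be odd, with $k=\min(2\alpha,6-4\alpha)_+$ for $\alpha\ge0$. Because $S_\pm<0.07$, we have $\mu=1$ on the support of $k$. Add $\int(k|\psi|^2)_\alpha=0$ and complete the square. The coefficient of $|\psi|^2$ becomes

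$$3\tan^2\alpha-1+k'-k^2/4.$$

This is at least $1$ for $|\alpha|\le1$, and at least $3\tan^21-6>0$ elsewhere. So $I>0$.

Now (4.1) forces $s=0$ and $g$ constant, which is a constant velocity. Call this solution $f_0$. A logarithmic solution would require

$$Q_0(f_1,f_0)+\partial_sQ_s(f_0,f_0)\big|_{s=0}=0$$

for some $f_1$. The first term vanishes, and the second is $-3\int\mu|f_0'|^2\ne0$. ∎

By (T3), we can fix $\gamma_1\in(0,\frac14)$ such that no exponent has real part in $(0,3\gamma_1]$.

### 4.2 Reference surfaces and a uniform Stokes estimate

Let the singular time be $0$. Put $\tau=-t$ and $\rho=(|\mathbf x|^2+\tau^2)^{1/2}$. Define an axial vector $\mathbf b(t)$ by

$$\dot{\mathbf b}=u_\Sigma(e_z/\tau)=O(|\log\tau|),\qquad\mathbf b(0)=0.$$

In the frame moving with $\mathbf b$, the part of $\tau\Sigma$ at distance of order one from the origin has a velocity bounded in every $C^k$, by (1.2). In this frame, interpolate its radius with that of the cone on $1\le|z|\le2$, and close both ends with fixed caps inside $B_3$.

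For small $\tau$ this gives closed surfaces $\Gamma^0_t$, equal to $\tau\Sigma$ in $B_{3/4}$. They have bounded geometry at scale $\rho$. They are transported by a field $v$ that equals $u_\Sigma(\mathbf x/\tau)$ in $B_{3/4}$, with $v-\dot{\mathbf b}$ bounded in every $C^k$ elsewhere. Let $D_t$ be the derivative along $v$.

Let $\mathcal C^k_a$ be the space of functions bounded by $\rho^a$ in $C^{k,1/2}$ at scale $\rho$. We use it on $\Gamma_t^0$ and in each phase within $B_5$. For time-dependent functions, the norm includes the supremum over $-t_0\le t<0$.

**Lemma 10.** *Let $k\ge2$ and $0<\gamma\le\gamma_1$. Consider*

$$-\operatorname{div}\mathsf T=F,\quad\operatorname{div}u=G\ \text{ off }\Gamma^0_t,\qquad[u]=0,\quad[\mathsf T]n=J\ \text{ on }\Gamma^0_t,$$

*with data supported in $B_4$. Uniformly in $t$, the finite-energy solution satisfies*

$$\|u-u(0)\|_{\mathcal C^k_\gamma}+\|p\|_{\mathcal C^{k-1}_{\gamma-1}}\le C\Big(\|F\|_{\mathcal C^{k-2}_{\gamma-2}}+\|(G,J)\|_{\mathcal C^{k-1}_{\gamma-1}}\Big).$$

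*The same holds with any other Hölder exponent in $(0,1)$.*

*Proof.* For the exact cone, Lemma 9 and (T3) show that homogeneous solutions satisfy

$$\int_{B_\vartheta}|\nabla u|^2\le C\vartheta^{1+6\gamma_1}\int_{B_1}|\nabla u|^2.$$

If $\varrho\to0$ and $\tau/\varrho\to0$, the viscosity of $\Gamma_t^0$, rescaled by $\varrho$, converges almost everywhere to that of the cone. Caccioppoli's inequality and Rellich compactness then give, for one small fixed $\vartheta$ and a large $R$,

$$\int_{B_{\vartheta\varrho}}|\nabla u|^2\le\vartheta^{1+4\gamma_1}\int_{B_\varrho}|\nabla u|^2\qquad(R\tau\le\varrho\le1/R),\tag{4.2}$$

whenever the data vanish in $B_\varrho$.

Decompose data of norm one into pieces supported where $\rho\asymp\varrho_0$, with $\varrho_0$ dyadic. For one piece, the energy estimate gives $\|\nabla u\|_2+\|p\|_2\le C\varrho_0^{\gamma+1/2}$. Iterating (4.2) and applying local Schauder estimates, we get

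$$\rho(|\nabla u|+|p|)\le C\varrho_0^\gamma\min\big((\rho/\varrho_0)^{2\gamma_1},\ (\varrho_0/\rho)^{1/2}\big),$$

with the corresponding Hölder bounds. For the pressure, one sums its oscillations over dyadic shells. Finally, sum over $\varrho_0$ and integrate $\nabla u$ from the origin. ∎

### 4.3 The perturbation equation

Let $u_\phi$ be the Stokes velocity of the normal graph of $\phi$ over $\Gamma^0_t$. Add a constant to it so that $u_\phi(0)=u_\Sigma(0)$. We undo this change of frame at the end. The graph, with normal $n_\phi$, moves with $u_\phi$ exactly when

$$D_t\phi=\mathcal F(\phi):=\frac{(u_\phi-v-\phi D_tn)\cdot n_\phi}{n\cdot n_\phi}.\tag{4.3}$$

Cut off $u_\Sigma(\mathbf x/\tau)-\dot{\mathbf b}$ and its pressure in $B_{3/4}$. The result solves the Stokes problem for $\Gamma^0_t$ up to bounded smooth errors supported away from the origin. By Lemma 10, $u_0-v$ and $\mathcal F(0)$ are bounded in $\mathcal C^k_{\gamma_1}$ for every $k$.

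Pull back the Stokes problem for the graph, extending $\phi$ along normals with a cutoff at scale $\rho$. Lemma 10 and a Neumann series show that $\mathcal F$ is analytic from a ball in $\mathcal C^{k+1}_{1+\gamma}$ to $\mathcal C^k_\gamma$, uniformly in $t$.

Let $\mathcal L=\mathcal F'(0)$. Second derivatives of $\phi$ enter its principal part only through the curvature. The flat-interface computation therefore gives the principal symbol

$$-\frac{|\mathbf k|}{1+\lambda}-i(u_0-v)\cdot\mathbf k.$$

On a patch of size comparable to $\rho$, the rest of the surface contributes a smooth term, controlled by Lemma 10.

We first add a damping term of finite rank. For $e_i,e_i^*\in C_c^\infty(\Sigma)$, write

$$\ell_i[\phi]=\int_\Sigma\tau^{-1}\phi(\tau\mathbf x)\,e_i^*(\mathbf x),\qquad a\cdot e=\sum_ia_i\,e_i(\mathbf x/\tau).$$

**Lemma 11.** *There are finitely many $e_i,e_i^*$ such that the solution $\phi=\mathcal Gf$ of*

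$$(D_t-\mathcal L)\phi+\ell[\phi]\cdot e=f,\qquad\phi(-t_0)=0,$$

*satisfies $\|\phi\|_{\mathcal C^{k+1}_{1+\gamma}}\le C\|f\|_{\mathcal C^k_\gamma}$. The bound is uniform for small $t_0$, $k\in\{2,3\}$ and $\gamma\in[\gamma_1/4,\gamma_1]$.*

*Proof.* Existence on compact time intervals follows from (T4). First use the damping $\mathsf a\phi/\rho$ instead, where $\mathsf a=N\tau/\rho$ and $N$ is large. Put $\psi=\rho^{-1-\gamma}|\phi|$. We claim that, uniformly in $N$,

$$\|\phi\|_{\mathcal C^{k+1}_{1+\gamma}}+\|\mathsf a\phi\|_{\mathcal C^k_{1+\gamma}}\le C\Big(\|f\|_{\mathcal C^k_\gamma}+\sup\,(1+\mathsf a)\psi\Big).\tag{4.4}$$

Fix a point, and let $\rho_0$ be the value of $\rho$ there. Follow a patch of size $c\rho_0$ backwards along $v$ for a time $c\rho_0$, and rescale by $\rho_0$. The geometry stays uniformly bounded, because $|\nabla v|\le C/\rho$ and $|v|\le C\log(2\rho/\tau)$.

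Freeze the principal symbol, and replace the rescaled damping coefficient by $\mathsf a_0(t)=N\tau/\rho_0$. The block of frequency $2^j$ then decays at rate $c2^j+\mathsf a_0$. Since $\mathsf a_0$ decreases in time, Duhamel's formula bounds both norms on the left of (4.4). The freezing errors are small at top order. Cutoff errors and nonlocal terms are of lower order, and are absorbed by interpolation. This proves (4.4).

Let $K=\sup\rho^{-\gamma}|\mathcal L\phi+f|$. The bound on $|v|$ gives $\rho D_t\log(\mathsf a\rho^{-1-\gamma})\le C_0$. Along trajectories, therefore,

$$\rho D_t(\mathsf a\psi)\le(C_0-\mathsf a)\,\mathsf a\psi+\mathsf aK.$$

Once $\rho/\tau\ge\sqrt N$, this ratio keeps increasing. After that, $\rho$ changes by at most a factor of two, and the remaining time is at most $\rho/\sqrt N$.

The differential inequality gives $\mathsf a\psi\le2K$ while $\mathsf a\ge2C_0$. In particular $\psi\le2K/\sqrt N$ while $\rho/\tau\le\sqrt N$. Integrating $D_t|\phi|\le K\rho^\gamma$ over the remaining time, we obtain everywhere

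$$(1+\mathsf a)\psi\le CK,\qquad\psi\le CK/\sqrt N.$$

By Lemma 10 with a smaller Hölder exponent, and interpolation, for every $\varsigma>0$ we have

$$K\le\varsigma\|\phi\|_{\mathcal C^{k+1}_{1+\gamma}}+C_\varsigma\sup\psi+C\|f\|_{\mathcal C^k_\gamma}.$$

Choose $\varsigma$ small and then $N$ large. Together with (4.4), this proves the estimate for the damping $\mathsf a\phi/\rho$.

In similarity variables this damping is multiplication by $N\langle\mathbf x\rangle^{-2}$. It is compact from $\mathcal C^{k+1}_{1+\gamma}$ to $\mathcal C^k_\gamma$. Truncation and smoothing approximate it in norm by operators $\phi\mapsto\ell[\phi]\cdot e$, uniformly for our $k$ and $\gamma$. The estimate persists for a close approximation. ∎

### 4.4 Removing the damping

**Lemma 12.** *There are $\gamma\in(\gamma_1/2,\gamma_1)$, $s_1>0$ and, for small $t_0$, a linear operator $\mathcal R$ such that*

$$(D_t-\mathcal L)\mathcal Rf=f\quad\text{for }\tau<t_0e^{-s_1},\qquad\|\mathcal Rf\|_{\mathcal C^3_{1+\gamma}}\le C\|\mathcal Gf\|_{\mathcal C^3_{1+\gamma}}.$$

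*The constant is independent of $t_0$.*

*Proof.* Put $s=\log(t_0/\tau)\ge0$. Let $\mathcal Y_\gamma$ be the space of vector functions $a(s)$ that are locally uniform limits of step functions, with norm $\sup e^{\gamma s}|a|$. Define

$$\mathcal V_{t_0}a=\ell[\mathcal G(a\cdot e)].$$

The function $\phi=\mathcal G(f+a\cdot e)$ solves the undamped equation at all times at which

$$(I-\mathcal V_{t_0})a=\ell[\mathcal Gf].\tag{4.5}$$

By Lemma 11 and the equation, $\mathcal V_{t_0}$ and $\partial_s\mathcal V_{t_0}$ are uniformly bounded on $\mathcal Y_\gamma$.

We show that $\mathcal V_{t_0}$ converges in norm as $t_0\to0$, for $\gamma\in[\gamma_1/2,\gamma_1]$. For $1\le c\le2$, the operator $\mathcal V_{t_0/c}$ equals $\mathcal V_{t_0}$ computed with the reference surfaces $c\,\Gamma^0_{t/c}$. The two families coincide in $B_{3/4}$. There, their Stokes velocities differ by a bounded element of $\mathcal C^k_{\gamma_1}$.

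Let $\gamma'=\gamma_1/4$, and take $\phi=\mathcal G(a\cdot e)$ with $\|a\|_{\mathcal Y_\gamma}\le1$. Then $\|\phi\|_{\mathcal C^3_{1+\gamma'}}\le Ct_0^{-\gamma'}$. Multiply $\phi$ and its linearized Stokes field by a cutoff that moves with $\mathbf b$, is supported in $B_{1/2}$, and equals one near the origin. This gives an approximate solution for the second family.

Each error is either supported away from the origin or carries the extra factor $\rho^{\gamma_1}$. By Lemma 10, the total error is $O(t_0^{-\gamma'})$ in $\mathcal C^2_\gamma$. Lemma 11 now gives

$$\|\mathcal V_{t_0}-\mathcal V_{t_0/c}\|_{\mathcal Y_\gamma\to\mathcal Y_\gamma}\le Ct_0^{\gamma-\gamma'}.$$

So the limit $\mathcal V$ exists.

The operator $\mathcal V$ is causal. It commutes with delays, since a delay only changes $t_0$. Its response to a step function is locally Lipschitz. Hence it is convolution with a matrix function $k$ supported in $s\ge0$. Boundedness on $\mathcal Y_{\gamma_1}$ gives $\int e^{\gamma_1s}|k|<\infty$.

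The function $\det\big(I-\int e^{\zeta s}k(s)\,ds\big)$ is holomorphic for $\operatorname{Re}\zeta<\gamma_1$ and tends to one at infinity. Choose $\gamma\in(\gamma_1/2,\gamma_1)$ so that it has no zero on $\operatorname{Re}\zeta=\gamma$. By (T2), $I-k*$ is invertible on the whole line with the weight $e^{\gamma s}$. Put

$$\mathcal Qg=\mathbf 1_{s\ge0}\,(I-k*)^{-1}(\mathbf 1_{s\ge s_1}g).$$

Then

$$(I-\mathcal V_{t_0})\mathcal Q=\mathbf 1_{s\ge s_1}+\mathcal E.$$

The error $\mathcal E$ comes from the tail of an integrable kernel and from $\mathcal V-\mathcal V_{t_0}$. So $\|\mathcal E\|\le1/2$ for large $s_1$ and small $t_0$. The function

$$a=\mathcal Q(I+\mathcal E)^{-1}\ell[\mathcal Gf]$$

solves (4.5) for $s\ge s_1$. Set $\mathcal Rf=\mathcal G(f+a\cdot e)$. ∎

### 4.5 Proof of Theorem 3

The function $\mathcal G\mathcal F(0)$ is bounded in $\mathcal C^4_{1+\gamma_1}$. It vanishes at $t=-t_0$ and has a bounded material derivative, so it is also $O(t_0)$ pointwise. By interpolation, it tends to zero in $\mathcal C^3_{1+\gamma}$ as $t_0\to0$.

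The remainder $\mathcal F(\phi)-\mathcal F(0)-\mathcal L\phi$ is quadratically small. By Lemmas 11 and 12, the map

$$\phi\mapsto\mathcal R\big(\mathcal F(\phi)-\mathcal L\phi\big)$$

is therefore a contraction on a small ball of $\mathcal C^3_{1+\gamma}$, once $t_0$ is small. Its fixed point solves (4.3) for $-t_0e^{-s_1}<t<0$. It is smooth there by parabolic regularity. Take any time in this interval as the initial time.

The value of $u_\phi$ at infinity is $\dot{\mathbf b}+O(1)$, which is integrable in time. Translating the surfaces by minus its time integral gives a solution of (1.1).

The graph is small at scale $\rho$. So it is embedded, and its curvature is $O(1/\rho)$. Since $\phi=O(\rho^{1+\gamma})$ with three scaled derivatives, the surfaces dilated by $1/\tau$ converge to $\Sigma$ in $C^3_{\rm loc}$. This proves properties 2 and 3.

Away from the origin, $D_t\phi$ is bounded, so the surfaces converge as $t\to0$. The limit is a small normal graph, of size $O(|\mathbf x|^{1+\gamma})$, over two capped cones with a common vertex. This proves property 1, and completes the proofs of Theorems 3 and 1. ∎
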